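# Rationality of the decay rate for oscillatory integral operators with polynomial phases

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the sharp $L^2$ decay rate of an oscillatory integral operator with an arbitrary real polynomial phase, damped or not, is rational whenever it is at most 1. This covers every polynomial phase in $2+n$ variables. Below 1 the rate is governed by semialgebraic conditions on the phase, while at the rate 2 it is not. The proof combines stationary sets with an approximation theorem for partial differential inequalities over valued fields.

## 1. Introduction and results

We study the operators
$$
T_\lambda u(x)=\int_{\mathbb B^n}e^{i\lambda S(x,\vartheta)}\,w(x,\vartheta)\,u(\vartheta)\,d\vartheta,\qquad x\in\mathbb B^m. \tag{1.1}
$$
Here $\mathbb B^n$ is the closed unit ball, $S$ is a real polynomial, and $w=|W|^\kappa$ with a real polynomial $W\not\equiv0$ and a rational $\kappa>0$. The undamped operator corresponds to $W=1$, and the classical damping factors to $W=\det S_{x\vartheta}$. The *decay rate* of $T_\lambda$ is
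$$
\sigma=\sup\{s\mid \|T_\lambda\|_{L^2\to L^2}=O(\lambda^{-s})\}.
$$
Testing on balls of radius $c/\lambda$ gives $\sigma\le\frac12\min(m,n)$.

If $m=n$ and $\det S_{x\vartheta}\neq0$, then $\sigma=n/2$ [Hö73]. For $m=n=1$, Phong and Stein expressed $\sigma$ through the Newton polygon [PhSt97] and found the optimal damping [PhSt98]. In higher dimensions, sharp rates are known for special classes. These include singularities of low type (see [Co99] and the survey [GrSe02]), certain homogeneous polynomials [GPT07], and, recently, phases in $2+1$ variables [Xu26], [LaT26]. For corank one singularities of arbitrary finite type, Comech [Co98] proved bounds which are in general not sharp, and showed that the factor $|\det S_{x\vartheta}|$ restores the rate $n/2$.

All these sharp rates are rational. For scalar oscillatory integrals, rationality is a general consequence of resolution of singularities [AGV88]. That argument does not apply to operators, since a resolution of $S$ destroys the splitting into $x$ and $\vartheta$. To our knowledge, the rationality of $\sigma$ was open even for $m=n=2$.

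In this paper we make no assumption on the corank, the type, or the homogeneity of the phase. We compare $\|T_\lambda\|$ with a quantity which involves no oscillation.

**Definition.** The *sublevel constant* is
$$
\mathcal L(\lambda)=\sup\ (|A|\,|B|)^{-1/2}\iint_{\{(x,\vartheta)\in A\times B\,:\ |\lambda S-a(x)-b(\vartheta)|\le1\}}w\,dx\,d\vartheta .
$$
The supremum is over sets $A\subset\mathbb B^m$, $B\subset\mathbb B^n$ of positive measure and real measurable functions $a,b$.

### Rationality of the decay rate

**Theorem 1.1.** *For every operator (1.1), the number $\min(\sigma,1)$ is rational, and*
$$
\lim_{\lambda\to\infty}\frac{\log\mathcal L(\lambda)}{\log\lambda}=-\min(\sigma,1). \tag{1.2}
$$

Since $\sigma\le\frac12\min(m,n)$, we obtain:

**Corollary 1.** *If $\min(m,n)\le2$, then $\sigma$ is rational for every polynomial phase and every damping factor $|W|^\kappa$.*

### Damping estimates

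**Corollary 2.** *Let $m=n=2$. A damping factor $w$ gives the optimal rate $\sigma=1$ if and only if $\mathcal L(\lambda)=O(\lambda^{-1+\varepsilon})$ for all $\varepsilon>0$. In particular, if $w$ gives this rate, so does every damping factor bounded by $\mathrm{const}\cdot w$.*

*Remark.* Let $S=(z_2-z_1^2)^2+z_1^p$, where $z=x-\vartheta$ and $p\ge4$ is even. Then
$$
\det S_{x\vartheta}=8(z_1^2-z_2)+2p(p-1)z_1^{p-2},
$$
and the singularities are of corank one and of type at most $p-2$. Take $w=|\det S_{x\vartheta}|^\kappa$. The set where $\frac14\le\lambda^{1/2}(z_1^2-z_2)\le\frac12$ and $z_1^p\le\frac1{2\lambda}$ gives $\mathcal L(\lambda)\ge c\lambda^{-1/2-1/p-\kappa/2}$. So the optimal rate requires $\kappa\ge1-2/p$, and the power 1 in [Co98] cannot be lowered for the class of all finite type singularities.

### Dependence on the phase

In dimension one, the decay rate is decided by the vanishing of Taylor coefficients. The following substitute holds in all dimensions.

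**Theorem 1.2.** *Fix $m,n,\kappa$, a bound for the degrees of $S$ and $W$, and a rational $q<1$. The pairs $(S,W)$ with $\sigma\le q$ form a semialgebraic set defined over $\mathbb Q$.*

Some restriction on $q$ is necessary.

**Theorem 1.3.** *For some $m=n$ there is a family of polynomial phases, depending linearly on parameters $c_1,c_2>0$, such that the undamped operator has*
$$
\sigma=2\quad\text{if } c_2\log(1+c_1)\ne4c_1,\qquad \sigma>2\quad\text{if } c_2\log(1+c_1)=4c_1 .
$$

Thus no semialgebraic criterion describes the decay of all operators with polynomial phases. We do not prove rationality when $\sigma>1$, and we do not determine logarithmic factors.

The use of o-minimality in Section 2 adapts the stationary set method of [BGZZ21]. Sublevel set operators were studied in [CCW99] and [PhStS01]. The boxes of Section 3 play the role of the Carnot–Carathéodory balls of [TW03]. Section 4 uses Kaplansky's analysis of pseudo-Cauchy sequences [Ka42] and the principal and parametric derivatives of differential algebra [Ko73]; Scanlon [Sc00] developed a related theory for one derivation. The vanishing of leading coefficients of scalar oscillatory integrals, which underlies Theorem 1.3, is studied in [DNS05].

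Sections 2–5 contain the proof of Theorem 1.1. Theorems 1.2 and 1.3 are proved in Section 6.

## 2. Using stationary sets: reduction to sublevel estimates

One half of (1.2) is elementary. Choose a Schwartz function $\chi\ge\mathbf 1_{[-1,1]}$ with compactly supported Fourier transform. Expanding $\chi(\lambda S-a-b)$ in a Fourier integral gives
$$
\mathcal L(\lambda)\le C\int_0^C\|T_{\lambda\tau}\|\,d\tau\le C_s\lambda^{-s},\qquad s<\min(\sigma,1). \tag{2.1}
$$
Splitting the range of $\lambda S$ into unit intervals gives $\mathcal L(\lambda)\ge c\lambda^{-1}$. This proves Theorem 1.1 when $\sigma\ge1$. In Sections 2–5 we assume $\sigma<1$.

"Definable" will mean definable in the o-minimal structure $\mathbb R_{\mathrm{an},\exp}$. We use cell decomposition, definable choice, and piecewise smoothness and monotonicity, with uniform bounds in families [vdDM96]. We also use that volumes of bounded semialgebraic sets are definable functions of the parameters [CLR00]. The same then holds for integrals of bounded semialgebraic functions over such sets.

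**Proposition 2.1.** *Let $\varepsilon>0$. If $\lambda$ is large and $\|T_\lambda\|\ge\lambda^{-1}$, there are sets $A\subset\mathbb B^m$, $B\subset\mathbb B^n$, $\Sigma\subset A\times B$ of positive measure, functions $a(x),b(\vartheta)=O(\lambda)$, and a number $w_0$ such that*
$$
|\lambda S-a-b|\le\lambda^\varepsilon\ \text{ and }\ w\ge w_0\ \text{ on }\Sigma,\qquad
w_0|\Sigma|\ge\lambda^{-\varepsilon}\|T_\lambda\|\,(|A||B|)^{1/2}. \tag{2.2}
$$
*These objects belong to definable families which depend only on $S,w,\varepsilon$.*

*Proof.* Fix integers $k,r$ with $3/(k-1)<\varepsilon/2$ and $r\varepsilon>2k+3$. The alternating product $\cdots T_\lambda T_\lambda^*T_\lambda$ of $k$ factors has Hilbert–Schmidt norm at least $\|T_\lambda\|^k$. Hence its kernel $K$ satisfies $\|K(\cdot,z_0)\|_2\ge c\|T_\lambda\|^k$ for some $z_0\in\mathbb B^n$.

The kernel of the product of the first $j$ factors has the form
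$$
\int e^{i\lambda\Phi_j}\,w_j\,dz_1\cdots dz_{j-1}.
$$
The $z_i$ lie alternately in the two balls, $\Phi_j$ is the alternating sum of the values of $S$ at consecutive points, and $w_j$ is the product of the values of $w$.

Let $\beta$ be a B-spline of class $C^{r+1}$ with integer knots, and put $\varphi=\beta^{(r)}$. Then $\int\varphi(s)e^{is}ds\neq0$. Define
$$
V_j(z_j,s)=\int\varphi(s-\lambda\Phi_j)\,w_j\,dz_1\cdots dz_{j-1},\qquad \Omega_j(z_j)=\max_s|V_j(z_j,s)| .
$$
These functions are bounded and definable, and $V_j$ is supported in $|s|\le C\lambda$. Integrating $V_k$ against $e^{is}$ gives $|K(\cdot,z_0)|\le C\lambda\Omega_k$. Also,
$$
V_{j+1}(z',s)=\int V_j(z,s\mp\lambda S)\,w\,dz, \tag{2.3}
$$
where $S$ and $w$ are evaluated at the pair of points $z,z'$. In particular, $\|\Omega_j\|_2\ge c\|\Omega_k\|_2\ge c\lambda^{-k-1}$ for all $j\le k$. Comparing $\Omega_k$ with $\Omega_1$, we find $j<k$ with
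$$
\|\Omega_{j+1}\|_2\ge\lambda^{-\varepsilon/2}\|T_\lambda\|\,\|\Omega_j\|_2. \tag{2.4}
$$

We next show that $V_j$ is concentrated near boundedly many values of $s$. The function
$$
G(z_j,s)=\int_{\lambda\Phi_j\le s}w_j\,dz_1\cdots dz_{j-1}
$$
is bounded and definable. So there are boundedly many definable points $s_l(z)=O(\lambda)$, off which $G(z,\cdot)$ is $C^{r+1}$ with monotone derivatives of orders up to $r+1$. By the mean value theorem and induction on the order,
$$
|\partial_s^{r+1}G|\le C\operatorname{dist}(s,\{s_l\})^{-r-1}.
$$
Away from these points $V_j=\beta*\partial_s^{r+1}G$. Therefore $|V_j(z,s)|\le C\lambda^{-r\varepsilon}$ unless $|s-s_l(z)|\le\lambda^\varepsilon$ for some $l$.

Choose definably a point $s'(z')=O(\lambda)$ at which $|V_{j+1}(z',\cdot)|$ is maximal. Use (2.3) at this point, multiply by $\Omega_{j+1}$, and integrate:
$$
\|\Omega_{j+1}\|_2^2\le\sum_l\iint_{|s'(z')\mp\lambda S-s_l(z)|\le\lambda^\varepsilon}\Omega_{j+1}(z')\,\Omega_j(z)\,w\,dz\,dz'+C\lambda^{-r\varepsilon}.
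$$
The last term is negligible. So is the region where one of the three factors is below $\lambda^{-r\varepsilon}$.

We may therefore fix $l$ and dyadic sizes of the three factors, losing $O(\log^3\lambda)$. Let $A$ and $B$ be the resulting level sets of $\Omega_{j+1}$ and $\Omega_j$, in the appropriate order, and let $\Sigma$ be the resulting domain of integration. By (2.4) and Chebyshev's inequality we get (2.2). ∎

## 3. Passing to the limit: boxes

Put $N=m+n$, and let $R$ be a real closed field. Until Section 6, $R=\mathbb R$.

**Definition.** A *valued differential field over $R$* is a field $L\supset R$ with commuting derivations $\partial_1,\dots,\partial_N$ and a valuation $v:L^\times\to\mathbb R$ such that
$$
v(\partial_if)\ge v(f),\qquad v(f_1^2+\dots+f_p^2)=2\min_i v(f_i).
$$
The elements of $R^\times$ are constants of valuation 0. The field also contains constants $t^\gamma$, $\gamma\in\mathbb R$, with $t^\gamma t^{\gamma'}=t^{\gamma+\gamma'}$ and $v(t^\gamma)=\gamma$.

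We write $\mathcal O_L$ for the valuation ring and $\bar L$ for the residue field. The latter is a formally real differential field. The *leading coefficient* of $f\neq0$ is the residue of $t^{-v(f)}f$. The valuation of a polynomial, or of a differential form, is the least valuation of its coefficients.

For $x\in L^m$ write $dx=dx_1\wedge\dots\wedge dx_m$, where $df=\sum\partial_if\,du_i$. Define $d\vartheta$ in the same way.

**Definition.** A *box* in $L$ consists of $x\in L^m$, $\vartheta\in L^n$ and $x_0,\vartheta_0,a\in L$ such that, with $b=t^{-1}S(x,\vartheta)-a$,
$$
v(x_0^2+|x|^2-1)\ge3,\qquad v(\vartheta_0^2+|\vartheta|^2-1)\ge3,\qquad v(a)\ge-1, \tag{3.1}
$$
$$
v(da\wedge dx)\ge v(dx),\qquad v(db\wedge d\vartheta)\ge v(d\vartheta), \tag{3.2}
$$
and such that its *exponent*
$$
E=\kappa\,v(W(x,\vartheta))+v(dx\wedge d\vartheta)-\tfrac12v(dx)-\tfrac12v(d\vartheta) \tag{3.3}
$$
involves only finite valuations.

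One should think of $t$ as $\lambda^{-1}$, and of $(x,\vartheta)$ as a parametrization of a piece of a sublevel set by the unit cube.

By (3.1), $x$ and $\vartheta$ have nonnegative valuations. Also $v(dx\wedge d\vartheta)\ge v(dx)+v(d\vartheta)$. Hence, if $E\le1$,
$$
0\le v(dx),\,v(d\vartheta),\,v(dx\wedge d\vartheta)\le2,\qquad 0\le v(W)\le1/\kappa. \tag{3.4}
$$

**Proposition 3.1.** *There is a box with $E\le\sigma$ in some valued differential field over $\mathbb R$.*

*Proof.* For each large integer $i$, put $\varepsilon=1/i$ and choose $\lambda=\lambda_i$ with $\|T_\lambda\|\ge\lambda^{-\sigma-\varepsilon}$. We take $\lambda_i$ as large as needed in terms of $i$, and apply Proposition 2.1. Since $|\Sigma|\le|A||B|$, the numbers $|A|,|B|,|\Sigma|,w_0$ are at least $\lambda^{-3}$.

First we construct a definable map $u\mapsto(x,\vartheta)$ from $(0,1)^N$ into $\Sigma$ whose Jacobian satisfies
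$$
|dx\wedge d\vartheta|\ge\lambda^{-\varepsilon}|\Sigma|\quad\text{almost everywhere}. \tag{3.5}
$$
A fixed proportion of $\Sigma$ lies in an open cell $\{z'\in\Sigma',\ g_1(z')<z_N<g_2(z')\}$. At the cost of a factor $C\log\lambda$, restrict $\Sigma'$ so that $g_2-g_1$ is constant within a factor 2. Put $z_N=g_1+u_N(g_2-g_1)$ and repeat with $\Sigma'$. This gives (3.5).

We now regard $a$, $b$, $e=\lambda S-a-b$, $x_0=\sqrt{1-|x|^2}$ and $\vartheta_0=\sqrt{1-|\vartheta|^2}$ as functions of $u$. Off a nowhere dense null set,
$$
da\wedge dx=0,\qquad db\wedge d\vartheta=0. \tag{3.6}
$$

Each coefficient of the form $dx$ has integral at most $C|A|$. This follows from Fubini's theorem and the area formula, because definable maps have boundedly many nondegenerate preimages of a point. So $|dx|\le\lambda^\varepsilon|A|$ off a set of measure $C\lambda^{-\varepsilon}$. Similarly $|d\vartheta|\le\lambda^\varepsilon|B|$.

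Suppose a definable function satisfies $|f|\le K$ off a set of measure $\delta$. Piecewise monotonicity on lines gives $\int_{|f|\le K}|\partial_lf|\le CK$. Hence $|\partial_lf|\le\Lambda K$ off a set of measure $\delta+C/\Lambda$.

Apply this repeatedly with $\Lambda=\lambda^{\varepsilon/i}$. We find a point $u_i$ near which (3.5) and (3.6) hold, and at which all derivatives of order at most $i$ of
$$
x,\quad \vartheta,\quad x_0,\quad\vartheta_0,\quad a/\lambda,\quad b/\lambda,\quad e,\quad dx/|A|,\quad d\vartheta/|B| \tag{3.7}
$$
exist and are bounded by $\lambda^{3\varepsilon}$.

Fix a nonprincipal ultrafilter $\mathcal U$ on $\mathbb N$. For real sequences with $|c_i|\le\lambda_i^{O(1)}$, put
$$
v(c)=-\lim_{\mathcal U}\frac{\log|c_i|}{\log\lambda_i}.
$$
Modulo the sequences with $v=\infty$, these form a valued field $\mathbb K$ with formally real residue field. Put $t^\gamma=(\lambda_i^{-\gamma})$.

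Consider formal series $f=\sum c_\nu u^\nu$ over $\mathbb K$ for which $v(f):=\inf v(c_\nu)>-\infty$. The function $v$ is the limit, as $\delta\downarrow0$, of the Gauss valuations $\min_\nu(v(c_\nu)+\delta|\nu|)$. It is therefore a valuation and has the required property for sums of squares. Clearly $v(\partial_if)\ge v(f)$. So the fraction field $L$ of this ring of series is a valued differential field over $\mathbb R$.

The Taylor coefficients at the points $u_i$ turn the functions (3.7) into elements of $\mathcal O_L$. Conditions (3.1) hold. Conditions (3.2) follow from (3.6) and $v(e)\ge0$. Moreover, $v(dx)\ge v(|A|)$ and $v(d\vartheta)\ge v(|B|)$. The constant terms give $v(dx\wedge d\vartheta)\le v(|\Sigma|)$ and $\kappa v(W)\le v(w_0)$. Now (2.2) yields $E\le\sigma$. ∎

## 4. Finite expansions

The box just constructed carries infinitely many data, so its exponent could a priori be any real number. We will replace it by a box with finitely many terms.

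For a differential field $k$, let $k[t^{\mathbb R}]$ be the ring of finite sums $\sum c_\gamma t^\gamma$ with $c_\gamma\in k$. The derivations act on the coefficients, and $v$ is the least exponent.

**Theorem 4.1.** *Let $L$ be a valued differential field over $R$, let $\boldsymbol\alpha\in L^s$, and let $C>0$. Let $\mathcal P$ be a finite set of differential polynomials with coefficients in $R[t^{\mathbb R}]$. Then there are a formally real differential field $k\supset R$ and $\boldsymbol\alpha'\in k[t^{\mathbb R}]^s$ such that*
$$
\min\big(v(P(\boldsymbol\alpha')),C\big)=\min\big(v(P(\boldsymbol\alpha)),C\big),\qquad P\in\mathcal P.
$$

### Preparation

Adjoin to $L$ independent differential indeterminates $g_\xi$, $\xi<\omega_1$, with the Gauss valuation. Thus the residues of all their derivatives are algebraically independent over $\bar L$. Let $L_\xi$ be generated by $L$ and the $g_\zeta$ with $\zeta<\xi$.

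Let $k$ be a formally real differential field containing all the $\bar L_\xi$, in which every compatible finite system
$$
\ell_i(z)=\rho_i,\qquad \ell_i\in k[\partial],\quad\rho_i\in k,
$$
has a solution. Here $k[\partial]$ is the ring of linear differential operators. *Compatible* means that $\sum D_i\ell_i=0$ implies $\sum D_i\rho_i=0$ for $D_i\in k[\partial]$.

Such a field exists. For a compatible system, $k$ embeds in the module $(k[\partial]z\oplus k)/\langle\ell_iz-\rho_i\rangle$. The symmetric algebra of this module, with the two units identified, is a polynomial ring containing a solution. Its fraction field is formally real, and we iterate this construction.

On sequences $(h_n)$ in $k[t^{\mathbb R}]$ with $v(h_n)$ bounded below, put $v(h)=\lim_{\mathcal U}v(h_n)$. Modulo the sequences with $v=\infty$, we get a valued differential field $M\supset k$. If $h\in M$ has its leading coefficient in $k$, then $v(h-ct^\gamma)>\gamma=v(h)$ for some $c\in k^\times$. Hence
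$$
v(h_n)=v(h)\quad\text{exactly, for $\mathcal U$-almost all } n. \tag{4.1}
$$

Let $F$ be a differential subfield of some $L_\xi$ containing $R[t^{\mathbb R}]$. An *embedding* of $F$ is a differential homomorphism $\iota:F\to M$ which fixes $R[t^{\mathbb R}]$ and preserves valuations and leading coefficients. Leading coefficients are regarded as elements of $k$.

**Lemma 4.2.** *Let $\iota$ be an embedding of $F\subset L_\xi$. Let $\alpha\in L$, and suppose that $\gamma=\sup_{f\in F}v(\alpha-f)$ is finite. Then there is $\alpha'\in L_{\xi+1}$ with $v(\alpha-\alpha')>v(\alpha-f)$ for all $f\in F$, such that $\iota$ extends to an embedding of the differential field generated by $F$ and $\alpha'$.*

We first deduce the theorem. Start with the fraction field of $R[t^{\mathbb R}]$ and fix a large $C'$. Apply the lemma as long as some component of $\boldsymbol\alpha$ has $\sup_fv(\alpha_l-f)\le C'$, taking unions at limit ordinals. A strictly increasing transfinite sequence of real numbers is countable, so the process stops before $\omega_1$.

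We obtain an embedding of a field containing a tuple $\tilde{\boldsymbol\alpha}$ with $v(\boldsymbol\alpha-\tilde{\boldsymbol\alpha})>C'$. For large $C'$ we have $v(P(\boldsymbol\alpha)-P(\tilde{\boldsymbol\alpha}))>C$ for all $P\in\mathcal P$. By (4.1), almost any term of a sequence representing $\iota\tilde{\boldsymbol\alpha}$ can serve as $\boldsymbol\alpha'$.

It remains to prove the lemma. Write $g=g_\xi$. Let $F\{X\}=F[X_\nu:\nu\in\mathbb N^N]$, where $X_\nu$ stands for $\partial^\nu X$. Order the multi-indices by length and then lexicographically. We write $P^\iota$ for the polynomial obtained by applying $\iota$ to the coefficients of $P$.

It suffices to find $\alpha'$ and $\alpha^*\in M$ such that $P(\alpha')$ and $P^\iota(\alpha^*)$ have the same valuation and leading coefficient for every nonzero $P\in F\{X\}$.

### The case when the supremum is attained

After a translation and a scaling over $F$, we may assume $v(\alpha)=\gamma=0$.

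Call $\nu$ *principal* if $\partial^\nu\bar\alpha$ is algebraic over the field generated by $\bar F$ and the earlier derivatives of $\bar\alpha$. Call it *parametric* otherwise. For principal $\nu$, the minimal polynomial gives a polynomial $\bar H$ over $\bar F$, with highest variable $X_\nu$, such that
$$
\bar H(\bar\alpha)=0,\qquad(\partial\bar H/\partial X_\nu)(\bar\alpha)\ne0.
$$
Differentiating shows that all indices in $\nu+\mathbb N^N$ are principal.

By Dickson's lemma, there are finitely many principal indices $\nu_i$ which are minimal in the coordinatewise order. Lift the corresponding polynomials to $H_i\in\mathcal O_F\{X\}$, without introducing new variables. For each principal $\nu$, choose $i$ with $\nu-\nu_i\in\mathbb N^N$ and put
$$
H_{(\nu)}=\partial^{\nu-\nu_i}H_i. \tag{4.2}
$$
The highest variable of $H_{(\nu)}$ is $X_\nu$, and its partial derivative in that variable is a unit at $\alpha$.

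Regard $\bar\alpha\in k$ as an element of $M$. Choose $\eta>0$ smaller than all the positive numbers $v(H_i(\alpha))$ and $v(H_i^\iota(\bar\alpha))$. Since derivations do not decrease valuations, $\eta$ is also smaller than all $v(H_{(\nu)}(\alpha))$ and $v(H_{(\nu)}^\iota(\bar\alpha))$. Put
$$
\alpha'=\alpha+t^\eta g,\qquad \alpha^*=\bar\alpha+t^\eta g.
$$

Let $P\neq0$ involve only the variables $X_\nu$ with $\nu\le\nu_0$. Put $z_\nu=\partial^\nu\alpha$ for parametric $\nu\le\nu_0$. For principal $\nu\le\nu_0$, solve $H_{(\nu)}(z)=0$ successively by Hensel's lemma in the completion of $L_\xi$. We obtain a point $z$ with $v(z_\nu-\partial^\nu\alpha)>\eta$. In the same way we obtain a point $z^*$ in the completion of $M$, with $v(z_\nu^*-\partial^\nu\bar\alpha)>\eta$.

The map $\iota$ extends to an isomorphism of valued fields $F(z)\to(\iota F)(z^*)$ which is the identity on residues. Indeed, a parametric coordinate has transcendental residue, so it generates the Gauss extension. A principal coordinate is a Hensel lift of a simple root. It generates an unramified extension of the completion of the preceding field, and such an extension is determined by its residue field.

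Consequently, the polynomials $P(z+t^\eta Y)$ and $P^\iota(z^*+t^\eta Y)$ have the same valuation and the same leading polynomial $\Pi(Y)$. The coefficients of $\Pi$ lie in $\bar L_\xi$. The derivatives of $\alpha'$ and of $\alpha^*$ correspond to values of $Y$ with residues $\partial^\nu g$, and these are algebraically independent over $\bar L_\xi$. So $P(\alpha')$ and $P^\iota(\alpha^*)$ have the same valuation and the same leading coefficient $\Pi(g)$. Since $v(\alpha-\alpha')=\eta>0$, this case is complete.

### The case when the supremum is not attained

Choose $f_j\in F$ such that $\gamma_j=v(\alpha-f_j)$ increases strictly to $\gamma$. Put
$$
\alpha'=\alpha+t^\gamma g .
$$
Then $v(\alpha-\alpha')=\gamma$ and $v(\alpha'-f_j)=\gamma_j$.

For $P\in F\{X\}$, expand $P(\alpha+Y)=\sum_dP_d(Y)$ into homogeneous parts. If $P\ne0$, let $d(P)$ be the largest $d$ which minimizes $v(P_d)+d\gamma$. We call $P$ *stable* if $d(P)=0$. For a stable $P$ and large $j$,
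$$
v\big(P(f_j+t^{\gamma_j}Y)-P(f_j)\big)>v(P(f_j)). \tag{4.3}
$$

Let $\mathcal A$ be the set of $P\in F\{X\}$ with
$$
v(P_0)\ge\gamma,\qquad v(P_1)\ge0,\qquad v(P_d)>(1-d)\gamma\quad(d\ge2).
$$
It is closed under addition, multiplication by $\mathcal O_F$, and the derivations. For $P\in\mathcal A$, the reduction $\bar P_1$ is a linear differential operator. Its coefficients belong to $\bar F$, because $\partial P/\partial X_\nu$ has the same residue at $\alpha$ as at $f_j$ for large $j$. These operators form a left ideal $\mathfrak l\subset\bar F[\partial]$.

In this case, call $\nu$ *principal* if it is the highest index of a nonzero element of $\mathfrak l$, and *parametric* otherwise.

*Every nonzero polynomial in the parametric variables is stable.* Suppose instead that $d=d(P)\ge1$. A suitable partial derivative of $P$ of order $d-1$, multiplied by $t^{-v(P_d)}$, then belongs to $\mathcal A$. It gives a nonzero element of $\mathfrak l$ with only parametric indices, which is impossible.

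Choose $H_i\in\mathcal A$ whose operators $\ell_i\in\mathfrak l$ are monic and have the finitely many minimal principal indices $\nu_i$ as their highest indices. For a large $j_0$, replace $\alpha$ by $t^{-\gamma_{j_0}}(\alpha-f_{j_0})$, and $H_i$ by $t^{-\gamma_{j_0}}H_i(f_{j_0}+t^{\gamma_{j_0}}X)$. Transform $f_j,\gamma_j,\gamma$ accordingly and discard the indices $j\le j_0$. We now have
$$
v(\alpha)=0<\gamma_j<\gamma,\qquad H_i\in\mathcal O_F\{X\},\qquad \bar H_i=\ell_i(X)+\mathrm{const},\qquad v(H_i(\alpha))\ge\gamma .
$$

Define $H_{(\nu)}$ by (4.2). There is $\eta_0>0$ such that each $H_{(\nu)}$ is congruent modulo $t^{\eta_0}$ to an affine polynomial with highest term $X_\nu$. These affine polynomials and the parametric variables generate $\mathcal O_F\{X\}$. By iteration, for every $P\in\mathcal O_F\{X\}$ and every $C$,
$$
P\equiv\sum_\beta Q_\beta\prod_\nu H_{(\nu)}^{\beta_\nu}\pmod{t^C}. \tag{4.4}
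$$
The sum is finite, and the $Q_\beta$ are polynomials over $\mathcal O_F$ in the parametric variables.

Let $c_i\in k$ be the residue of $t^{-\gamma}H_i(\alpha')$. It equals $\ell_i(g)$ plus an element of $\bar L_\xi$. Hence the residues $\partial^{\nu-\nu_i}c_i$ of the elements $t^{-\gamma}H_{(\nu)}(\alpha')$ are algebraically independent over $\bar F$.

We claim that there is $\alpha^*\in M$ with
$$
v(\alpha^*-\iota f_j)\ge\gamma_j\ \text{ for all } j,\qquad v\big(H_i^\iota(\alpha^*)-t^\gamma c_i\big)>\gamma\ \text{ for all } i. \tag{4.5}
$$

This claim finishes the proof. Let $P\in\mathcal O_F\{X\}$ be nonzero. Then $P(\alpha')\ne0$, and we use (4.4) with $C>v(P(\alpha'))$. By (4.3), each nonzero $Q_\beta$ has the same valuation and leading coefficient at $\alpha'$ and at $\alpha^*$, and this coefficient is in $\bar F$. The same agreement holds for each $H_{(\nu)}$, by (4.5). Algebraic independence excludes cancellation between the leading terms in (4.4). So $P(\alpha')$ and $P^\iota(\alpha^*)$ have the same valuation and leading coefficient.

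### Construction of $\alpha^*$

The ring $\bar F[\partial]$ is Noetherian, so the relations $\sum\bar D_i\ell_i=0$ form a finitely generated module. Its generators also generate the relations over $k[\partial]=k\otimes_{\bar F}\bar F[\partial]$. Below, $\eta$ denotes a positive number which may be decreased finitely many times.

Take one generator, lift it to operators $D_i\in\mathcal O_F[\partial]$, and put $Q=\sum D_iH_i$. The reduction of $Q$ is constant, and it vanishes because $v(Q(\alpha))\ge\gamma>0$. Apply (4.4) to $t^{-\eta}Q$:
$$
Q\equiv Q_0+t^\eta\sum_\nu G_\nu H_{(\nu)}\pmod{t^{\gamma+1}},\qquad G_\nu\in\mathcal O_F\{X\}, \tag{4.6}
$$
where $Q_0$ involves only parametric variables. Evaluation at $\alpha'$ shows that $t^{-\gamma}Q_0(\alpha')$ has nonnegative valuation and residue $\sum\bar D_ic_i$. Since $Q_0$ is zero or stable, there is $j_1$ such that
$$
v\Big(Q_0^\iota(y)-t^\gamma\sum_i\bar D_ic_i\Big)\ge\gamma+\eta
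$$
for all $y\in M$ with $v(y-\iota f_{j_1})\ge\gamma_{j_1}$.

Put $r_i(y)=H_i^\iota(y)-t^\gamma c_i$ and $\mu(y)=\min_iv(r_i(y))$. For these $y$, and for each of the finitely many generators, (4.6) gives
$$
v\Big(\sum_iD_i^\iota\,r_i(y)\Big)\ge\min(\mu(y),\gamma)+\eta. \tag{4.7}
$$

Represent $\iota f_j$ and the coefficients of $H_i^\iota,D_i^\iota$ by sequences in $k[t^{\mathbb R}]$. Fix $j\ge j_1$, and consider the $n$-th terms $f_{j,n},H_{i,n},D_{i,n}$. For $\mathcal U$-almost all $n$, the following hold.

- All exponents in these terms are nonnegative.
- The coefficients of $H_{i,n}-\bar H_i$ and $D_{i,n}-\bar D_i$ have positive valuations.
- We have $\mu(f_{j,n})\ge\gamma_j$, by (4.1).
- Inequality (4.7), with $\eta/2$ in place of $\eta$, holds for all $y\in k[t^{\mathbb R}]$ with $v(y-f_{j,n})\ge\gamma_j$. Otherwise a sequence of counterexamples would contradict (4.7) in $M$.

For such $n$, start with $y=f_{j,n}$. Suppose that $\mu=\mu(y)<\gamma+\eta/2$, and let $\rho_i\in k$ be the coefficient of $t^\mu$ in $r_i(y)$. The last property gives $\sum\bar D_i\rho_i=0$ for every generator. Thus the system $\ell_i(z)=-\rho_i$ is compatible and has a solution $z\in k$. Replacing $y$ by $y+t^\mu z$ increases $\mu$ and preserves $v(y-f_{j,n})\ge\gamma_j$.

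All exponents which occur lie in the additive semigroup generated by $\gamma$ and the finitely many exponents of $f_{j,n}$ and $H_{i,n}$. This semigroup has finitely many elements below $\gamma+\eta$. So the iteration ends with an element $y_{j,n}$ for which $\mu\ge\gamma+\eta/2$.

The number $\eta$ does not depend on $j$. Let $j(n)$ be the largest $j\le n$ such that $y_{j,n}$ is defined and $v(f_{j,n}-f_{j',n})\ge\gamma_{j'}$ for all $j'\le j$. Then $j(n)\to\infty$ along $\mathcal U$, and $\alpha^*=(y_{j(n),n})$ satisfies (4.5). This proves Lemma 4.2 and Theorem 4.1. ∎

## 5. Lower bounds and rationality

Call a box *finite* if its entries lie in $k[t^{\mathbb R}]$ for a formally real differential field $k\supset R$.

Let $\mathcal P$ consist of the expressions in (3.1), the polynomial $W$, and the coefficients of the forms in (3.2) and (3.3). These are differential polynomials of order at most one. By (3.4) and Theorem 4.1, with $C>3+1/\kappa$, every box with $E\le1$ can be replaced by a finite box with the same exponent.

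**Proposition 5.1.** *If there is a finite box over $\mathbb R$ with $E\le1$, then $\mathcal L(\lambda)\ge\lambda^{-E-\varepsilon}$ for every $\varepsilon>0$ and all large $\lambda$. In particular, $\min(\sigma,1)\le E$.*

*Proof.* Take a small $\delta>0$ and then a large integer $r$. Consider the leading coefficients of $W$, of $dx\wedge d\vartheta$, and of one coefficient of least valuation in each of $dx$ and $d\vartheta$. Their inverses, together with the derivatives of order at most $r+1$ of the coefficients of the box, generate a finitely generated $\mathbb R$-subalgebra of $k$. By the Artin–Lang theorem [BCR98], this algebra has an $\mathbb R$-homomorphism $\pi$ to $\mathbb R$.

Replace $t$ by $\lambda^{-1}$, and each coefficient $c$ of the box by the real polynomial
$$
\sum_{|\nu|\le r+1}\pi(\partial^\nu c)\,u^\nu/\nu!.
$$
For $P\in\mathcal P$, each coefficient in the expansion of $P$ in powers of $t$ becomes a polynomial in $u$. If that coefficient is zero in $k$, the polynomial is $O(|u|^r)$. If $r\delta$ is large, such terms are negligible on the cube $Q=[-\lambda^{-\delta},\lambda^{-\delta}]^N$.

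We obtain polynomial maps $x(u),\vartheta(u),a(u)$ and $b=\lambda S-a$, with degrees bounded independently of $\lambda$. On $Q$, each of $|W|$, $|dx|$, $|d\vartheta|$, $|dx\wedge d\vartheta|$ is comparable to $\lambda^{-v}$, where $v$ is its valuation. Moreover,
$$
|x|^2,\ |\vartheta|^2\le1+C\lambda^{-3},\qquad |da\wedge dx|\le C|dx|,\qquad|db\wedge d\vartheta|\le C|d\vartheta|. \tag{5.1}
$$

By Bézout's theorem, the image $\Sigma$ of $Q$ under $(x,\vartheta)$ has measure at least $c\lambda^{-v(dx\wedge d\vartheta)-N\delta}$. By (3.4) and (5.1), the part of $\Sigma$ outside $\mathbb B^m\times\mathbb B^n$ is negligible.

Choose a semialgebraic subset of $Q$ which $x$ maps bijectively onto $A=x(Q)$. It has dimension at most $m$ and bounded complexity, hence bounded $m$-dimensional measure [YC04]. The area formula gives $|A|\le C\lambda^{-v(dx)}$. Similarly, $B=\vartheta(Q)$ satisfies $|B|\le C\lambda^{-v(d\vartheta)}$.

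By (5.1), the derivative of $a$ along the fibres of $x$ is bounded. The same argument, applied to $a$ on one fibre, shows that its set of values has bounded length. This set also has boundedly many components. So it is covered by boundedly many unit intervals, with semialgebraic centres $a_l(x)$. In the same way we get centres $b_{l'}(\vartheta)$.

Thus $\Sigma$ is covered by boundedly many sets $\{|\lambda S-a_l(x)-b_{l'}(\vartheta)|\le1\}$. One of them gives $\mathcal L(\lambda)\ge c\lambda^{-E-N\delta}$. The last assertion follows from (2.1). ∎

*Proof of Theorem 1.1.* Recall that $\sigma<1$. Proposition 3.1 and Theorem 4.1 give a finite box with $E\le\sigma$. By Proposition 5.1, no finite box has a smaller exponent than $\sigma$. Hence $E=\sigma$. Proposition 5.1 and (2.1) now give (1.2).

Suppose that $\sigma$ is irrational. Choose a $\mathbb Q$-linear map $\theta:\mathbb R\to\mathbb R$ with $\theta(1)=0$ and $\theta(\sigma)=1$. The substitution
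$$
t^\gamma\longmapsto t^{\gamma-\delta\theta(\gamma)}
$$
is a differential ring homomorphism of $k[t^{\mathbb R}]$ which fixes the rational powers of $t$.

Only finitely many exponents occur in the values of the polynomials $P\in\mathcal P$ on our box. For small $\delta>0$, the substitution preserves the order of these exponents and of the numbers $-1$ and $3$. It therefore takes the box to another finite box. Since (3.3) is a rational combination of valuations, the new exponent is $\sigma-\delta\theta(\sigma)=\sigma-\delta$. This contradicts Proposition 5.1. ∎

## 6. Dependence on the coefficients

### Rates below 1

*Proof of Theorem 1.2.* Let $c$ be the vector of coefficients of $(S,W)$, now allowed to lie in any real closed field $R$. Call $(R,c)$ *admissible* if some valued differential field over $R$ contains a box with $E\le q$. By Sections 3–5, $(\mathbb R,c)$ is admissible exactly when $\sigma\le q$.

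Admissibility is preserved by ultraproducts. Given boxes in fields $L_i$, take the sequences with valuations bounded below, modulo those whose valuations tend to infinity along $\mathcal U$. This is a valued differential field over the ultraproduct of the $R_i$. Conditions (3.1) and (3.2) pass to the limit, and so does the exponent, by (3.4).

Next let $(R,c)$ be admissible, and choose a finite box by Theorem 4.1. Fix the powers of $t$ which occur in it, and regard their coefficients as unknowns. Require the same coefficients in the expansions of the polynomials $P\in\mathcal P$ to vanish, or not to vanish, as for our box. This is a finite system of differential equations and inequations over $\mathbb Z[c]$. Any solution in an ordered differential extension of $R$ gives a box with the same exponent.

The theory of ordered fields with $N$ commuting derivations has a model completion, with quantifier elimination [Tr05], [Ri06]. So the solvability of this system is a semialgebraic condition on $c$, defined over $\mathbb Q$ and independent of $R$. Thus every admissible pair satisfies a semialgebraic condition over $\mathbb Q$ which implies admissibility.

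There are countably many such conditions. If no finite union of them covered all admissible pairs, an ultraproduct would give an admissible pair satisfying none. Hence a finite union suffices. ∎

### The rate 2

For $u=(u_1,u_2,u_3)\in\mathbb R^6\times\mathbb R^2\times\mathbb R^2$, put $r_i=|u_i|^2$ and $\rho=r_2+r_3$. Define
$$
g=(r_1-\rho)(r_1-2\rho),\qquad h=\rho\big[(2\rho-r_1)(\rho+c_1r_2)-c_2(r_1-\rho)\rho\big],
$$
and let $\Phi(s,u)=s\,g(u)+h(u)$ on $\mathbb R^{11}$. The polynomials $g$ and $h$ are homogeneous of degrees 4 and 6. Away from the origin, $dg\neq0$ and $h\ne0$ on the cone $g=0$. Indeed, $h=\rho^2(\rho+c_1r_2)$ where $r_1=\rho$, and $h=-c_2\rho^3$ where $r_1=2\rho$.

**Lemma 6.1.** *There is an absolute constant $K$ such that, for smooth $\psi$ supported in a fixed ball,*
$$
\int e^{i\lambda\Phi}\psi=\lambda^{-2}I\,\psi(0)+O\big(\lambda^{-2-1/12}\|\psi\|_{C^K}\big).
$$
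*Here $I$ is a nonzero constant multiple of $c_1^{-1}\log(1+c_1)-4/c_2$.*

*Proof.* Let $\hat\psi(\tau,u)=\int e^{is\tau}\psi(s,u)\,ds$. In polar coordinates $u=r\omega$, the integral is
$$
\iint\hat\psi(\lambda r^4g(\omega),r\omega)\,e^{i\lambda r^6h(\omega)}\,r^9\,dr\,d\omega .
$$
Split it smoothly at $r=\lambda^{-1/6+1/84}$. The outer part is $O(\lambda^{-3})$. Away from $g(\omega)=0$ this follows from the decay of $\hat\psi$. Near that set it follows from integration by parts in $r$, since $h\ne0$ and $r\partial_r$ preserves the form of the amplitude.

In the inner part, use $g$ as a coordinate on the sphere near its zero set. With $\Lambda=\lambda r^4$, the integral in $\omega$ is
$$
2\pi\Lambda^{-1}\psi(0)\int\delta(g)\,e^{i\lambda r^6h}\,d\omega+O(\Lambda^{-1}r+\Lambda^{-2}).
$$
The error contributes $O(\lambda^{-2-1/12})$. Integrating the main term in $r$ gives the lemma with
$$
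I=\frac{\pi i}3\int\delta(g)\,h^{-1}\,d\omega .
$$

To evaluate this, put $r_2=\rho\theta$, so that $du=\mathrm{const}\cdot r_1^2\,dr_1\,\rho\,d\rho\,d\theta$. On both components of the cone, $|\partial_{r_1}g|=\rho$. By homogeneity, $I$ is proportional to
$$
\int_0^1\frac{d\theta}{1+c_1\theta}-\frac4{c_2}. \qquad∎
$$

*Proof of Theorem 1.3.* For $z=(z_1,\dots,z_{11})\in(\mathbb R^{2K})^{11}$, put $Q(z)=(|z_1|^2,\dots,|z_{11}|^2)$. Let $m=n=11+22K$ and
$$
S(x,\vartheta)=\Phi(y-Q(z)),\qquad (y,z)=x-\vartheta .
$$
Then $T_\lambda$ is the restriction to the unit balls of convolution with
$$
e^{i\lambda\Phi(y-Q(z))}\chi_1(y-Q(z))\prod_l\chi_2(z_l),
$$
where the cutoffs equal 1 on large balls. The multiplier of this convolution at $(\tau,\zeta)$ is
$$
\int e^{i\lambda\Phi(y)-i\tau\cdot y}\chi_1(y)\,dy\ \prod_{l=1}^{11}\int e^{-i\tau_l|z_l|^2-i\zeta_l\cdot z_l}\chi_2(z_l)\,dz_l .
$$
The product is $O((1+|\tau|)^{-K})$. By Lemma 6.1,
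$$
\|T_\lambda\|\le C\lambda^{-2}\big(|I|+\lambda^{-1/12}\big).
$$

Conversely, let $f\not\equiv0$ be smooth, even, nonnegative and supported in the unit ball. Then $\langle T_\lambda f,f\rangle=\int e^{i\lambda\Phi}\psi$, where
$$
\psi(y)=\int(f*f)(y+Q(z),z)\,dz,\qquad\psi(0)>0.
$$
Hence $\sigma=2$ when $I\neq0$, and $\sigma\ge2+\frac1{12}$ when $I=0$. ∎
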